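# Global action–angle coordinates for the elliptic Calogero–Moser and Ruijsenaars–Schneider systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global real-analytic action–angle coordinates for the real elliptic Calogero–Moser system, its relativistic version, and the standard compactification of the latter. The result holds for any number of particles and any rectangular period lattice. The centre-of-mass phase space is the standard toric $\mathbb C^{n-1}$ in the first two cases and the standard toric $\mathbb{CP}^{n-1}$ in the third. This determines the range of the actions and all singular Liouville fibres.

## 1. Introduction

### 1.1 The systems

Fix $n\ge2$ and $T>0$. Put $q=e^{-T}$ and $\Lambda=2\pi\mathbb Z+iT\mathbb Z$, and let $\wp$ be the Weierstrass function of $\Lambda$. Write $x_{jl}=x_j-x_l$ and

$$s(z)=2\sin\frac z2\prod_{r\ge1}\frac{(1-q^re^{iz})(1-q^re^{-iz})}{(1-q^r)^2}.$$

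We treat three systems of particles on a circle.

* **CM** (Calogero–Moser): $g>0$ and $H=\frac12\sum p_j^2+g^2\sum_{j<l}\wp(x_{jl})$.
* **RS** (Ruijsenaars–Schneider): $0<g<T$, $\varepsilon=1$, $\eta=-ig$.
* **CRS** (compactified RS): $0<g<2\pi/n$, $\varepsilon=i$, $\eta=g$.

In the last two cases the Hamiltonian is $\frac12(S_1+S_{n-1}/S_n)$, where

$$S_r=\sum_{|\mathcal A|=r}\ \prod_{j\in\mathcal A}e^{\varepsilon p_j}\prod_{j\in\mathcal A,\ l\notin\mathcal A}f(x_{jl}),\qquad f(x)=\Big(\frac{s(x+\eta)s(x-\eta)}{s(x)^2}\Big)^{1/2}.$$

For CM and RS the phase space is $\mathcal M=\{x_1<\dots<x_n<x_1+2\pi\}\times\mathbb R^n$, with $\omega=\sum dx_j\wedge dp_j$. It splits as $T^*\mathbb R\times M$. The first factor has coordinates $\frac1n\sum x_j$ and $P=\sum p_j$. The centre-of-mass phase space $M$ is the set where both vanish.

For CRS put $N=2\pi-ng$. Then $\mathcal M=T^*\mathbb R\times M$, where

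$$M=\mathbb P_N:=\{u\in\mathbb C^n:\textstyle\sum|u_j|^2=N\}/U(1)$$

carries the form induced by $i\sum du_j\wedge d\bar u_j$ [FG16]. With $u_0=u_n$ and $x_{n+1}=x_1+2\pi$, the particle variables are given by

$$x_{j+1}-x_j=g+|u_j|^2,\qquad p_j=P/n+\arg u_{j-1}-\arg u_j .$$

They are local Darboux coordinates where $\prod u_j\neq0$.

By the *integrals* we mean the coefficients of $\det(k-L(z))$, with $L(z)$ the Lax matrix of Section 2. A *Liouville fibre* is a connected component of a joint level set of the integrals in $M$. The mirror map $R:(x_j,p_j)\mapsto(-x_{n+1-j},p_{n+1-j})$ is an antisymplectic involution of $M$. For CRS it is $u_j\mapsto\bar u_{n-j}$.

### 1.2 Previous results

For the trigonometric limits ($T=\infty$) of these three systems, Ruijsenaars [R95] constructed global action–angle maps. They were rederived by Hamiltonian reduction in [FA, FK11, FK12]. There the actions are read off from the eigenvalues of a single matrix.

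For finite $T$, Krichever [K80] integrated the complex CM system in theta functions. Near generic fibres the actions are known to be periods on the spectral curve, by work of Gorsky–Nekrasov [GN], Krichever–Phong [KP] and, including the relativistic case, Krichever [K98]. These results are local in the base. They do not give the range of the real actions, the singular fibres, or global coordinates.

Fehér and Görbe [FG16] constructed the CRS system and its Lax matrix on $\mathbb{CP}^{n-1}$. Liashyk, Ma, Reshetikhin and Sechin [LMRS] described the stratification of the trigonometric CM system by low-dimensional tori. They state that a similar stratification exists in the elliptic case and defer it to future work. I know of no earlier proof of this, and of no global action–angle theorem for any of the three elliptic systems with general $n$.

### 1.3 New results

**Theorem 1.** *In each of the three cases, the periods (8) define real-analytic, Poisson commuting functions $I_1,\dots,I_{n-1}$ on all of $M$, with the following properties.*

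1. *For CM and RS there is a real-analytic symplectomorphism $\zeta:M\to(\mathbb C^{n-1},\,i\sum d\zeta_j\wedge d\bar\zeta_j)$ with $|\zeta_j|^2=I_j$.*
2. *For CRS there is a real-analytic symplectomorphism $\zeta:M\to\mathbb P_N$ with $|\zeta_j|^2=I_j$ for $j<n$.*
3. *The integrals are functions of $I$, and the Liouville fibres are exactly the tori $I=\mathrm{const}$.*
4. *One can choose $\zeta$ so that $\zeta\circ R=\bar\zeta$. It is then unique up to the signs of the $\zeta_j$.*

Thus every commuting flow rotates the $\zeta_j$ with constant frequencies. The angles are flow times measured from mirror-symmetric states. There are no hyperbolic or focus-focus fibres and no monodromy.

**Corollary 2.** *Consider CM or RS.*

1. *Define $a_1,\dots,a_n$ by $a_j-a_{j+1}=I_j+g$ and $\sum a_j=P$. The phase space of indistinguishable particles ($\mathcal M$ modulo cyclic relabelling) is symplectomorphic to*
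$$\hat M_c=\mathbb C^{n-1}\times\mathbb C^\times,\qquad \hat\omega_c=i\sum_{j<n}dz_j\wedge d\bar z_j+\frac{i\,dz_n\wedge d\bar z_n}{2|z_n|^2},$$
*with $|z_j|^2=a_j-a_{j+1}-g$ for $j<n$ and $|z_n|=e^{-a_1}$.*
2. *$I_j=0$ if and only if the $j$-th and $(j+1)$-st largest eigenvalues of $L(z)$ coincide somewhere on $\operatorname{Re}z=-\pi$.*
3. *For CM, Kolmogorov's condition $\det(\partial^2H/\partial I_j\partial I_l)\ne0$ holds on an open dense set of actions.*

The other compactification intervals for $g$ found in [FG16] are not treated here.

### 1.4 Method

The model space $\hat M_c$ comes from Fehér and Görbe's description [FG17] of a reduction of the Heisenberg double of $SU(n,n)$, which builds on [R95, FK11]. There a rank-one constraint confines the variables to a closed polyhedron $a_j-a_{j+1}\ge g$. The torus bundle over its interior is completed to $\hat M_c$ by the coordinates $(a_j-a_{j+1}-g)^{1/2}\times\text{phase}$. Nonvanishing matrix entries next to the diagonal control the gauge at the boundary.

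We show that the same polyhedron and completion govern the elliptic actions, and we use the same gauge argument for CRS. The role of the rank-one constraint is played by the rank-one residue of $L(z)$. It forces half of every real spectral curve, singular or not, to be a planar surface. This gives globally defined periods, much as for Harnack curves [KO]. A factorization argument in the spirit of [RST] then shows that they generate a torus action.

## 2. The Lax matrices

The function $s$ is odd and entire, has simple zeros at $\Lambda$, and satisfies

$$s'(0)=1,\qquad s(z+2\pi)=-s(z),\qquad s(z+iT)=-e^{T/2-iz}s(z).$$

Put $E=s'/s$ and $\phi(z,x)=\dfrac{s(z+x)}{s(z)s(x)}$. Both are $2\pi$-periodic in each argument, and

$$E(z+iT)=E(z)-i,\qquad \phi(z+iT,x)=e^{-ix}\phi(z,x),\qquad \phi(z,x)=z^{-1}+E(x)+O(z).$$

Comparing Fourier coefficients gives the following fact.

**(F)** *Let $h$ be entire and $2\pi$-periodic. If $h(z+iT)=\mu h(z)$ with $\mu\notin q^{\mathbb Z}$, then $h=0$. If $h(z+iT)=h(z)+\mu$, then $\mu=0$.*

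Let $X=\operatorname{diag}(e^{ix_j})$. For CM we use Krichever's matrix in the form

$$L_{jj}(z)=p_j-igE(z),\qquad L_{jl}(z)=-ig\,\phi(z,x_{jl})\quad(j\ne l).\tag{1}$$

Since $\phi(z,x)\phi(z,-x)=\wp(z)-\wp(x)$, on $M$ the function $\frac12\operatorname{tr}L(z)^2-H$ depends only on $z$.

For RS and CRS we use Ruijsenaars' matrix [R87]

$$L_{jl}(z)=s(\eta)\,v_j\,\phi(z,x_{jl}+\eta)\,v'_l,\qquad v_jv_j'=e^{\varepsilon p_j}\prod_{l\ne j}f(x_{jl}).\tag{2}$$

Frobenius' formula for an $r\times r$ determinant,

$$\det\big[s(\eta)\phi(z,x_{jl}+\eta)\big]=\frac{s(z+r\eta)}{s(z)}\prod_{j<l}f(x_{jl})^{-2},$$

gives

$$\det(k-L(z))=\sum_{r=0}^n(-1)^rk^{n-r}S_r\,\frac{s(z+r\eta)}{s(z)}.\tag{3}$$

For RS take $v_j=v_j'>0$. For CRS we use a global gauge, as in [FG16]. Put $V_j^\pm=\prod_{l\ne j}s(x_{jl}\pm g)/s(x_{jl})$. All gaps are at least $g$, and $s>0$ on $(0,2\pi)$. Hence $V_j^+=|u_j|^2(\rho_j^+)^2$ and $V_j^-=|u_{j-1}|^2(\rho_j^-)^2$, with $\rho_j^\pm$ positive analytic functions of $x$. Take

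$$v_j=\bar u_j\rho_j^+,\qquad v_j'=e^{iP/n}u_{j-1}\rho_j^-.$$

The only entries that could be singular when some $u_j$ vanishes are, with cyclic indices,

$$L_{j,j+1}(z)=s(g)e^{iP/n}\rho_j^+\rho_{j+1}^-\,|u_j|^2\phi(z,-|u_j|^2).\tag{4}$$

They are analytic, depend only on $x$, $P$ and $z$, and never vanish for $0<\operatorname{Im}z<T$. So $L$ is analytic on all of $\mathcal M$.

Set $c=-\pi$ for CM and RS, and $c=-\pi-ng/2$ for CRS. Let $z^*=2c-\bar z$.

**Lemma 3.**

1. *$L(z)$ is $2\pi$-periodic and holomorphic off $\Lambda$. Moreover $L(z+iT)$ equals $X^{-1}L(z)X-g$ for CM and $e^{-i\eta}X^{-1}L(z)X$ otherwise. The largest pole order at $z=0$ among the coefficients of $\det(k-L(z))$ is exactly one.*
2. *For CM and RS, $L(z)^\dagger=L(z^*)$. For RS, $L(z)$ is positive definite on $\operatorname{Re}z=c$, and its eigenvalues have positive imaginary part for $c<\operatorname{Re}z<c+\pi$. For CRS, $L(z)L(z^*)^\dagger=1$.*
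3. *If two points of $\mathcal M$ have the same $x$ and $P$, and their Lax matrices are conjugate by a constant diagonal matrix, then the points coincide.*
4. *For CM the function $H$ is proper on $M$, and for RS so is $S_1$.*

*Proof.* (1) The periodicities follow from those of $E$ and $\phi$. For CM the residue has rank one and nonzero trace, which gives the last claim. Otherwise use (3), where the term $r=1$ (RS) or $r=n$ (CRS) has a pole.

(2) For CM this is immediate from (1). For RS put $w=e^{-iz}$. For real $x$,

$$-i\phi(z,x-ig)=\sum_{r\in\mathbb Z}\frac{(qe^{g})^re^{irx}}{q^r-w}.$$

Indeed, the series converges because $0<g<T$. Both sides have the same poles, residues and multiplier, so (F) applies to their difference. Thus

$$L(z)=is(\eta)\sum_{r\in\mathbb Z}\frac{(qe^g)^r}{q^r-w}\,(X^rv)(X^rv)^\dagger .$$

Here $is(\eta)>0$ and the vectors $X^rv$ span $\mathbb C^n$. The claims follow, since $w<0$ on $\operatorname{Re}z=c$ and $\operatorname{Im}w>0$ in the strip.

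For CRS it suffices to treat $\prod u_j\ne0$. The function

$$\phi(z,x_j-x+g)\,\phi(-z-ng,x_l-x+g)\prod_r\frac{s(x-x_r-g)}{s(x-x_r)}$$

is elliptic in $x$. Its poles are at the $x_r$ and, if $j=l$, at $x_j+g$. Summing residues gives

$$s(g)^2\sum_rV_r^-\,\phi(z,x_{jr}+g)\,\phi(-z-ng,x_{lr}+g)=\delta_{jl}/V_j^+ ,$$

which is the claim.

(3) For CM and RS the diagonal of $L$ determines $p$. For CRS, the entries (4) force the conjugating matrix to be scalar. The residue at $z=0$ then determines all products $\bar u_ju_l$, and hence the point of $\mathbb P_N$.

(4) On the real line $\wp$ is bounded below and, for RS, $f$ has a positive lower bound. Both blow up at collisions. Since $P=0$, a bound on $H$ or $S_1$ bounds the momenta and keeps the particles apart. ∎

For an eigenvalue $k$ put $\ell=k$ for CM and $\ell=\varepsilon^{-1}\log k$ otherwise. In every case the shift $z\mapsto z+iT$ acts by $\ell\mapsto\ell-g$.

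On the line $\operatorname{Re}z=c$ we choose continuous real values $\lambda_1(z)\ge\dots\ge\lambda_n(z)$ of $\ell$, one for each eigenvalue. For CM and RS they are determined by the ordering. For CRS they are determined by the further conditions

$$\lambda_n\ge\lambda_1-2\pi,\qquad \sum\lambda_j=P-i\log s(z+ng)+i\log s(z),$$

where $\log s$ is a holomorphic branch on $-2\pi<\operatorname{Re}z<0$. This sum decreases by $ng$ under $z\mapsto z+iT$. So in all cases

$$\lambda_j(z+iT)=\lambda_j(z)-g.\tag{5}$$

## 3. The real spectral curves

Fix a point of $\mathcal M$. Consider the curve $\det(k-L(z))=0$, modulo $z\mapsto z+2\pi$ and $(z,\ell)\mapsto(z+iT,\ell-g)$. Let $\Sigma$ be its compact normalization, a branched cover of $\mathbb C/\Lambda$.

**Lemma 4.** *The curve is reduced and $\Sigma$ is connected. The eigenvalue $k$ has exactly one pole $P_\infty$ on $\Sigma$, which is simple and lies over $z=0$. For RS and CRS it has exactly one zero $P_0$, which is simple and lies over $z=-n\eta$.*

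*Proof.* For a monic polynomial of degree $n$ with roots $k_j$, the product $\prod\max(1,|k_j|)$ is comparable to the largest modulus of a coefficient. By Lemma 3(1), it is comparable to $|z|^{-1}$ near $z=0$. So the pole orders of $k$, counted with the multiplicities of the components, add up to one.

It remains to exclude a component of degree $d<n$ without poles. The symmetric polynomials in its $d$ eigenvalues would be entire and $2\pi$-periodic.

* For CM, their sum shifts by $-dg$ under $z\mapsto z+iT$, contradicting (F).
* For RS, their sum has multiplier $e^{-g}\notin q^{\mathbb Z}$. It therefore vanishes, contradicting positivity.
* For CRS, their product has multiplier $e^{-idg}\notin q^{\mathbb Z}$. It therefore vanishes, contradicting unitarity.

For RS and CRS, the residue theorem for $dk/k$ shows that there is exactly one zero. The formula for $\det L$ in (3) locates it. ∎

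Call $z$ *exceptional* if $z\in\Lambda$, or $L(z)$ has a multiple eigenvalue, or (for RS and CRS) $\det L(z)=0$. There are finitely many exceptional points modulo $\Lambda$.

By (5), the graph of $\lambda_j$ is a closed loop in the unnormalized curve. We call it the $j$-th *band*. Let $\Sigma_+\subset\Sigma$ be the preimage of the cylinder $c\le\operatorname{Re}z\le c+\pi$.

**Proposition 5.** *The surface $\Sigma_+$ is connected and has genus zero. Exactly one of its boundary circles, $O$, lies over $\operatorname{Re}z=c+\pi$, and it covers that circle without ramification. The other boundary circles correspond bijectively to the connected components of the union of the bands.*

*Proof.* By Lemma 3(2), $\Sigma$ has an antiholomorphic involution $(z,\ell)\mapsto(z^*,\bar\ell)$. Its fixed set is the *whole* preimage of the two circles $\operatorname{Re}z=c$ and $\operatorname{Re}z=c+\pi$, because $L$ is Hermitian or unitary there.

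This fixed set is a smooth curve. At a point of ramification index $e$, the preimage of a line consists of $2e$ rays. So the cover is unramified over both circles.

The surface $\Sigma$ is the double of $\Sigma_+$, so $\Sigma_+$ is connected. If $\Sigma_+$ has genus $\gamma_+$ and $b$ boundary circles, then $\Sigma$ has genus

$$\gamma=2\gamma_++b-1.$$

Let $\delta$ be the number of pairs of equal eigenvalues, summed over the points of the circle $\operatorname{Re}z=c$. The union of the $n$ bands has at least $n-\delta$ components. The boundary circles over $\operatorname{Re}z=c$ map onto this union, and at least one further circle lies over $\operatorname{Re}z=c+\pi$. Hence

$$b\ge n-\delta+1.\tag{6}$$

Now regard $s(z)\det(k-L(z))$ as a binary form of degree $n$. Its coefficients are entire and have no common zero. Its discriminant

$$s(z)^{2n-2}\prod_{j<l}(k_j-k_l)^2$$

is entire. It has $2n-2$ zeros modulo $\Lambda$, because the product has constant multipliers.

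Near any $z$, a constant Möbius change of $k$ makes all roots finite. A point of ramification index $e$ then gives $e(e-1)$ ordered pairs of roots whose differences vanish to order at least $1/e$. So it contributes at least $e-1$ to the order of the discriminant. Each of the $\delta$ coincidences contributes at least $2$, since the roots are holomorphic there. The Riemann–Hurwitz formula gives

$$2\gamma-2\le2n-2-2\delta.$$

Together with (6), this yields $n-\delta\ge\gamma\ge2\gamma_++n-\delta$. So $\gamma_+=0$, and every inequality used for (6) is an equality. ∎

Let $O_j$ be the boundary circle corresponding to the component that contains band $j$. If bands $j$ and $l$ meet, then $O_j=O_l$.

## 4. The actions

On $\Sigma_+\setminus\{P_0,P_\infty\}$ the function $\operatorname{Im}\ell$ is single-valued. For RS we take $\operatorname{Im}\ell=\arg k\in[0,\pi]$, using Lemma 3(2). So we can define the real one-form

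$$\beta=(\operatorname{Re}z-c)\,d\operatorname{Re}\ell+\operatorname{Im}\ell\;d\operatorname{Im}z .\tag{7}$$

It is closed, since $d\beta=\operatorname{Re}(dz\wedge d\ell)=0$. It vanishes along every $O_j$. Define

$$I_j=\frac1\pi\int_{O_{j+1}}^{O_j}\beta,\qquad j=1,\dots,n-1.\tag{8}$$

By Proposition 5, the circles $O_j$ generate $H_1(\Sigma_+)$. For CM and RS the removed points lie on $O$. Thus $\beta$ is exact and (8) does not depend on the path.

For CRS, $P_\infty\notin\Sigma_+$, while $P_0$ is an interior point with $\operatorname{Re}z-c=N/2$. Since $\operatorname{Re}\ell=\arg k$, the period of $\beta$ around $P_0$ is $\pi N$. So (8) is well defined modulo $N$.

We may choose the path to avoid exceptional values of $z$ and to have its ends on bands $j+1$ and $j$. The same $z$-path then lifts to the curves of all nearby phase points. Therefore $I_j$ is real-analytic everywhere, including at points whose curve is singular. Changing $P$ adds a real constant to $\ell$, so $I_j$ is a function on $M$.

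For CRS we fix a real lift as follows. At the point $m_*=[0:\dots:0:\sqrt N]$, every term of $S_r$ with $0<r<n$ contains a factor $f(g)=0$. The curve is therefore $k^n=\pm s(z+ng)/s(z)$, and its bands are disjoint. The rotation $k\mapsto e^{2\pi i/n}k$ preserves $\beta$ and takes band $j+1$ to band $j$.

Integrate from band $j+1$ to a point near $P_0$, turn through the angle $2\pi/n$ in the local coordinate $k$, and return along the rotated path. In the limit of a small turn this gives $I_j(m_*)\equiv N/n$. Since $\mathbb P_N$ is simply connected, $I_j$ has a unique real-analytic lift with $I_j(m_*)=N/n$. We use this lift and put $I_n=N-\sum_{j<n}I_j$.

If two bands meet, then two adjacent bands meet, where for CRS adjacency is cyclic. Hence

$$\text{two bands meet}\ \Longrightarrow\ \begin{cases}I_j=0\text{ for some }j<n&\text{(CM, RS)},\\ I_j\in N\mathbb Z\text{ for some }j\le n&\text{(CRS)}.\end{cases}\tag{9}$$

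### A local formula

For $\tau\in\mathbb R$, let $U_\tau\subset\mathcal M$ be the open set where the line $\mathbb R+i\tau$ contains no exceptional point. It is a union of level sets of the integrals. Each phase point lies in $U_\tau$ for all but finitely many $\tau$ modulo $T$.

On $U_\tau$, continue $\lambda_j(c+i\tau)$ to a holomorphic function $\ell_j(z)$ near this line. Let $k_j(z)$ be the corresponding eigenvalue and $\Pi_j(z)$ its spectral projector.

The involutions over the reflections in $\operatorname{Re}z=c$ and $\operatorname{Re}z=c+\pi$ each fix a point of the sheet $k_j$, so they preserve that sheet. Composing them shows that $k_j$ and $\Pi_j$ are $2\pi$-periodic. Put

$$J_j=\frac1{2\pi}\int_{-\pi}^{\pi}\ell_j(c+i\tau+t)\,dt=\frac1\pi\int_0^\pi\operatorname{Re}\ell_j(c+i\tau+t)\,dt .$$

**Lemma 6.** *On $U_\tau$ the function $I_j-(J_j-J_{j+1})$ is locally constant. For CM and RS its modulus is at most $n(g+T)$.*

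*Proof.* Put $z_1=c+\pi+i\tau$. Compute (8) along a path in three pieces. Follow the sheet $k_{j+1}$ over the segment $[c+i\tau,z_1]$, then an arc of $O$ avoiding $P_\infty$, and then the sheet $k_j$ backwards.

Integration by parts shows that the outward integral of $\beta$ along $k_j$ is $\pi(\operatorname{Re}\ell_j(z_1)-J_j)$.

The arc covers a segment from $z_1$ to $z_1+i\nu T$, with $\nu\in\mathbb Z$ and $|\nu|\le n$. On it $\beta=\pi\,d\operatorname{Re}\ell+\operatorname{Im}\ell\,d\operatorname{Im}z$. Continuation along it takes $\operatorname{Re}\ell_{j+1}(z_1)$ to $\operatorname{Re}\ell_j(z_1)-\nu g$, modulo $2\pi$ for CRS. Therefore

$$I_j=J_j-J_{j+1}-\nu g+\frac1\pi\int_{\rm arc}\operatorname{Im}\ell\;d\operatorname{Im}z,$$

modulo $2\pi\mathbb Z+N\mathbb Z$ for CRS. If for RS the arc passes through $P_0$, we indent it. This does not affect the formula, because $\beta-\pi\,d\operatorname{Re}\ell$ is bounded near $P_0$.

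The last term vanishes for CM and CRS. For RS it is the signed length of the part of the arc where $k<0$. Its modulus is at most $nT$. It lies in $T\mathbb Z+\{0,\pm(\tau-ng)\}$, since on the arc $k$ can change sign only at $P_0$.

So $I_j-J_j+J_{j+1}$ is continuous, takes countably many values, and satisfies the stated bound. ∎

**Lemma 7.** *For CM and RS there are a point $z_0$ with $\operatorname{Re}z_0=c$ and a constant $K$ such that*

$$|I_j-\lambda_j(z_0)+\lambda_{j+1}(z_0)|\le K\quad\text{on }M.\tag{10}$$

*The map $I:M\to\mathbb R^{n-1}$ is proper, $I_j\ge-K$ everywhere, and at some point all $I_j$ are positive.*

*Proof.* Choose a rectangle $\Omega=[c,c+\pi]+i[\tau_0,\tau_1]$, with $\tau_0<\tau_1$, that avoids $\Lambda$. For RS require also that it avoids the zeros of $s(z+r\eta)$ for $1\le r\le n$. Put $z_0=c+i\tau_0$ and $\lambda_j^0=\lambda_j(z_0)$.

We claim that, uniformly on $\Omega\times M$, every value of $\operatorname{Re}\ell$ lies within a constant $K_1$ of some $\lambda_j^0$.

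For CM, the matrix $L(z)-L(z_0)$ is uniformly bounded, because the poles in $x_{jl}$ cancel. The claim follows since $L(z_0)$ is Hermitian.

For RS, comparison with $z=z_0$ shows that the $r$-th term of (3) has modulus uniformly comparable to $|k|^{n-r}e^{\lambda^0_1+\dots+\lambda^0_r}$. If $\log|k|$ is far from all $\lambda_j^0$, the term with $r=\#\{j:\lambda^0_j>\log|k|\}$ dominates the sum of the others. Then $k$ is not a root, which proves the claim.

Given a phase point, choose $\tau\in[\tau_0,\tau_1]$ so that it lies in $U_\tau$. Follow $\lambda_j$ from $z_0$ to $c+i\tau$, and then $\operatorname{Re}\ell_j$ horizontally. This continuous function stays in a union of $n$ intervals of length $2K_1$. Hence $|J_j-\lambda_j^0|\le2nK_1$, and Lemma 6 gives (10). In particular $I_j\ge-K$.

The sum $\sum\lambda_j^0$ is constant on $M$. So a bound on $I$ bounds all $\lambda_j^0$, and hence $H$ or $S_1$. Properness follows from Lemma 3(4).

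Finally, for fixed $x$ and $p_1\ge\dots\ge p_n$, formulas (1) and (3) give $\lambda_j^0=p_j+O(1)$. Large momentum gaps therefore make all $I_j$ positive. ∎

## 5. The flow of an eigenvalue

The next lemma is a form of the known dynamical $r$-matrix structure [Sk, NKSR]. We prove it directly, with the convention $\{x_j,p_l\}=\delta_{jl}$.

**Lemma 8.** *Let $y$ be non-exceptional, and let $k$ be an eigenvalue of $L(y)$ with projector $\Pi$. Regard the corresponding $\ell$ as a local complex function on $\mathcal M$, and write $\dot F=\{F,\ell\}$. Then $\dot x_j=\Pi_{jj}$ and*

$$\dot L(z)=[A(z)+D,L(z)],$$

*where*

$$A_{jl}(z)=\Pi_{jl}\,\phi(z-y,x_{jl})\quad(j\ne l),\qquad A_{jj}(z)=\Pi_{jj}E(z-y).$$

*The matrix $D$ is diagonal, independent of $z$, and smooth in $y$ and the phase point.*

*Proof.* For CRS assume first that $\prod u_j\ne0$. A diagonal change of gauge only changes $D$. So for RS and CRS we may take

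$$L_{jl}=\phi(z,x_{jl}+\eta)\,b_l,\qquad b_l=s(\eta)v_lv_l'.$$

From $dk=\operatorname{tr}(\Pi\,dL(y))$ we get $\dot x_j=\partial\ell/\partial p_j=\Pi_{jj}$. Hence

$$A(z+iT)=X^{-1}A(z)X-i\operatorname{diag}(\dot x).\tag{11}$$

Let $\mathbf 1=(1,\dots,1)^t$. Choose $D$ so that $(A(0)+D)\mathbf 1=0$, and put $Y=\dot L-[A+D,L]$. This matrix is regular at $z=y$, because $[\Pi,L(y)]=0$. By (11), $Y_{jl}$ has multiplier $e^{-i(x_{jl}+\eta)}$ under $z\mapsto z+iT$, where we set $\eta=0$ for CM. By (F), it suffices to show that $\operatorname{Res}_0Y=0$ and, for CM, that $Y_{jj}=0$.

*The CM case.* We have

$$\phi(z-y,-x)\phi(z,x)=\phi(y,x)\big(E(z-y)-E(z)\big)+\partial_x\phi(y,x).$$

Indeed, both sides are elliptic in $z$, with the same residues and the same constant term at $z=y$. This identity gives

$$[A,L]_{jj}=\big(E(z-y)-E(z)\big)[\Pi,L(y)]_{jj}-\operatorname{tr}\big(\Pi\,\partial_{x_j}L(y)\big)=\dot p_j .$$

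So $Y_{jj}=0$. The residue $\operatorname{Res}_0Y=-ig\,\mathbf 1\mathbf 1^t(A(0)+D)$ has equal rows and zero diagonal, so it vanishes.

*The RS and CRS cases.* Write $\Pi_{jl}=\psi_j\chi_l$ and $\alpha_j=b_j\psi_j$. Define

$$\Psi(x)=\sum_l\phi(y,x-x_l)\alpha_l,\qquad \Xi(x)=\sum_l\chi_l\,\phi(y,x_l-x).$$

Let $\Psi_j$ and $\Xi_j$ be their constant Laurent coefficients at $x_j$. Since $\operatorname{Res}_0Y=\mathbf 1\big(\dot b^{\,t}+b^t(A(0)+D)\big)$, this residue vanishes exactly when

$$\dot b_j=\chi_j\Psi_j-\alpha_j\Xi_j\quad\text{for all }j.\tag{12}$$

The eigenvector equations and first-order perturbation theory give

$$\Psi(x_j+\eta)=k\psi_j,\qquad b_j\,\Xi(x_j-\eta)=k\chi_j,\qquad \partial_jk=\chi_j\Psi'(x_j+\eta)+\alpha_j\Xi'(x_j-\eta),$$

where $\partial_j$ is the derivative in $x_j$ at fixed $b$. The product $\Psi(x+\eta)\Xi(x)$ is elliptic. Comparing residues, we find

$$\Psi(x+\eta)\Xi(x)=\text{const}+k\sum_l\Pi_{ll}\big(E(x-x_l+\eta)-E(x-x_l)\big).$$

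Subtract the constant Laurent coefficient at $x_j$ from the one at $x_j-\eta$. The result is

$$\partial_jk+\frac k{b_j}(\chi_j\Psi_j-\alpha_j\Xi_j)=-k\sum_{l\ne j}\Pi_{ll}\,(\log f^2)'(x_{jl}).\tag{13}$$

On the other hand, $\partial\log k/\partial\log b_l=\Pi_{ll}$ and

$$\{\log b_j,x_l\}=-\varepsilon\delta_{jl},\qquad \{\log b_j,\log b_l\}=-\varepsilon(\log f^2)'(x_{jl})\quad(j\ne l).$$

Thus

$$\frac{\dot b_j}{b_j}=-\frac{\partial_jk}{k}-\sum_{l\ne j}\Pi_{ll}\,(\log f^2)'(x_{jl}).$$

Together with (13), this proves (12).

*The boundary for CRS.* Return to the global gauge and subtract a scalar so that $D_n=0$. The matrix $\dot L-[A,L]$ is smooth across $\prod u_j=0$, and it equals $[D,L]$ off that set. The entries (4) do not vanish, so each $D_j-D_{j+1}$ extends smoothly. The equation then holds everywhere by continuity. ∎

In particular, all eigenvalues Poisson commute. So the $J_j$ commute with each other and with the integrals. By Lemma 6, so do the $I_j$.

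The flows of the $J_j$ are complete in $U_\tau$. Indeed, they preserve $P$, move $\sum x_j$ at constant speed, and preserve the compact level sets of the integrals in $M$. The flows of the $I_j$ are therefore complete on $M$.

## 6. The torus action

**Proposition 9.** *Let $m\in U_\tau$ and $\theta\in\mathbb R^n$. Let $m(t)$ be the trajectory of $\sum\theta_jJ_j$ with $m(0)=m$.*

1. *Suppose $\theta\in2\pi\mathbb Z^n$. If $\sum\theta_j=0$, then $m(1)=m$. For CM and RS, $m(1)$ is always a cyclic relabelling of $m$.*
2. *If the bands of $m$ are disjoint and $m(1)=m$, then $\theta\in2\pi\mathbb Z^n$.*

*Proof.* Apply Lemma 8 to each $\ell_j(y)$, multiply by $\theta_j$, sum over $j$, and average over $y\in(\mathbb R+i\tau)/2\pi\mathbb Z$. We obtain

$$\dot L(z)=[Q(z,t),L(z)],\qquad \sum\dot x_j=\sum\theta_j .$$

The matrix $Q$ is $2\pi$-periodic and satisfies (11). It is holomorphic off the lines $\operatorname{Im}z\in\tau+T\mathbb Z$, including at the points of $\Lambda$.

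By moving the contour, we see that its restrictions $Q^+$ and $Q^-$ to the upper and lower sides of $\mathbb R+i\tau$ extend holomorphically across that line. Since $A$ has residue $\Pi$ at $z=y$,

$$Q^+-Q^-=-i\Theta,\qquad \Theta(z,t)=\sum\theta_j\Pi_j(z,t).$$

Solve $\dot G=QG$ with $G(z,0)=1$. Then

$$L(z,t)=G\,L(z,0)\,G^{-1},\qquad G(z+iT,t)=X(t)^{-1}G(z,t)X(0).\tag{14}$$

Near the line, the first relation gives $\Theta(z,t)G^-=G^-\Theta(z,0)$. Uniqueness for linear differential equations now gives

$$G^+(z,t)=G^-(z,t)\,e^{-it\Theta(z,0)}.\tag{15}$$

(1) At $t=1$ the jump (15) disappears, so $G(z,1)$ is entire. It is bounded by (14), because $X$ is unitary. Hence it is a constant matrix $G$, and $GX(0)=X(1)G$.

The matrix $X$ has simple spectrum. So $x(1)$ is a cyclic relabelling of $x(0)$, and $G$ is diagonal after that relabelling. If $\sum\theta_j=0$, then $\sum x_j$ is conserved and the relabelling is trivial. Now apply Lemma 3(3).

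(2) Here $G(z,1)$ commutes with $L(z)$. Let $\Gamma$ be its eigenvalue on the eigenline of $L(z)$ belonging to $k$. By (14), $\Gamma$ is a holomorphic function on $\Sigma$ away from a finite set and the preimage of $\mathbb R+i\tau$. Both $\Gamma$ and $1/\Gamma$ are bounded, because $G$ and $G^{-1}$ are.

By (15), $\Gamma^+=e^{-i\theta_j}\Gamma^-$ near the sheet $k_j$. So $\log|\Gamma|$ is a bounded harmonic function on $\Sigma$ minus a finite set. It is therefore constant, and $\Gamma$ is locally constant.

Since the bands are disjoint, the line $\operatorname{Re}z=c$ has no exceptional point. By (5), band $j$ over the segment from $c+i\tau$ to $c+i\tau+iT$ joins the upper side of the sheet $k_j$ to its lower side. Thus $\Gamma^+=\Gamma^-$ there, and $e^{-i\theta_j}=1$. ∎

Apply this with $\theta=\sum t_j(e_j-e_{j+1})$, where the $e_j$ are the standard basis vectors, and use Lemma 6. We conclude that **$I$ is the moment map of an analytic action of $(\mathbb R/2\pi\mathbb Z)^{n-1}$ on $M$, and the action is free wherever the bands are disjoint.**

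Such points exist, by (9) and Lemma 7 for CM and RS, and at $m_*$ for CRS. So the action is effective.

## 7. Proofs of the main results

We use three published facts.

* **(T1)** A connected symplectic $2d$-manifold with an effective Hamiltonian $d$-torus action and a proper moment map is determined by the moment image, up to an equivariant symplectomorphism intertwining the moment maps [De; KL, §6].
* **(T2)** If such a manifold is compact, its Liouville volume is $(2\pi)^d$ times the volume of the image [DH].
* **(T3)** An equivariant diffeomorphism of a manifold with a torus action that preserves each orbit has the form $m\mapsto t(m)\cdot m$, with $t$ a smooth invariant map to the torus [HS].

### Proof of Theorem 1

*The moment image.* Call the hyperplanes occurring in (9) *walls*, and the components of their complement *cells*. Over a cell the action is free, so $I$ is a submersion there. Also $I$ is proper. Hence $I(M)$ contains every cell that it meets. The action is effective, so regular points are dense. Therefore $I(M)$ is the closure of a union of cells.

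For CM and RS the cells are the open orthants. Lemma 7 gives $I(M)=[0,\infty)^{n-1}$.

For CRS, the point $I(m_*)$ lies in the cell $\Delta=\{I_1,\dots,I_n>0\}$, so $\bar\Delta\subset I(M)$. The standard moment map $(|u_j|^2)_{j<n}$ on the same manifold has image $\bar\Delta$. By (T2) the two images have equal volume, so $I(M)=\bar\Delta$.

By (T1) there is a smooth equivariant symplectomorphism $\zeta$ as in parts 1 and 2.

*The fibres.* The fibres of $I$ are torus orbits, so the integrals are constant on them. Conversely, the integrals determine $I$, modulo $N$ for CRS. Thus $I$ is constant on each Liouville fibre. This proves part 3.

*Normalization.* The map $R$ preserves the integrals. For CM it transposes $L$ and permutes the indices, and otherwise it preserves each $S_r$. Hence $I\circ R=I$. (For CRS the difference is constant, and it is zero because $R^2=1$.) Being antisymplectic, $R$ inverts the torus action.

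Identify $M$ with the model by $\zeta$. By (T3), $R(m)=t(m)\cdot\bar m$ for a smooth invariant $t$. Since $M$ is simply connected, $t$ has a smooth invariant square root. Replace $\zeta$ by $t^{-1/2}\cdot\zeta$. The new map is an equivariant diffeomorphism with $|\zeta_j|^2=I_j$ and $\zeta\circ R=\bar\zeta$.

The section on which all $\zeta_j$ are positive is fixed by $R$, so it is Lagrangian. Hence $\zeta$ is symplectic over the interior of the moment image, and by density everywhere.

Two such maps differ by a smooth torus-valued function $t$ with $t=t^{-1}$, that is, by constant signs. This proves part 4.

*Analyticity.* Work on a closed ball centred at the origin in the coordinates $\zeta$. For CRS use the $n$ charts in which one homogeneous coordinate is positive.

Approximate $\zeta_j$ in $C^1$ by a real-analytic function on $M$. Average it over the torus with the weight of $\zeta_j$, and symmetrize under $R$. We get analytic coordinates $\zeta_j'$, $C^1$-close to $\zeta_j$, with the same weights and with $\zeta'_j\circ R=\bar\zeta_j'$.

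By equivariance, $\zeta_j'$ vanishes where $\zeta_j$ does. Elsewhere the ratio $\zeta_j'/\zeta_j$ is invariant and uniformly close to $1$. It is real, because $R$ preserves each orbit.

In the coordinates $\zeta'$, the function $I_j$ is analytic, rotation-invariant, and zero on $\zeta_j'=0$. Hence $I_j=|\zeta_j'|^2F_j$, with $F_j$ analytic and close to $1$. So $\zeta_j=\zeta_j'\sqrt{F_j}$ is analytic. ∎

### Proof of Corollary 2

(1) Relabelling conjugates $L$ by a permutation matrix, so the $a_j$ descend to the quotient. The trace (CM) or determinant (RS) of $L$ shows that $\sum J_j-P$ is constant. By Lemma 6, $da_j=dJ_j$. By Proposition 9(1), the $a_j$ generate an $n$-torus action on the quotient.

Suppose $\theta$ acts trivially. The motion of $\sum x_j$ forces $\sum\theta_j\in2\pi\mathbb Z$, so we may assume $\sum\theta_j=0$. Then Proposition 9(2) gives $\theta\in2\pi\mathbb Z^n$. So the action is effective.

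The map $a$ is proper, because $I$ is proper and relabelling shifts the centre of mass by $2\pi/n$. Its image is $\{a_j-a_{j+1}\ge g\}$. This is also the image of the proper moment map of $\hat M_c$ given by the stated formulas. Apply (T1).

(2) If bands $j$ and $j+1$ meet, then $I_j=0$ by (8). Conversely, suppose $I_j$ is the only vanishing action. The torus action is not free at such a point, so two adjacent bands meet. They must be bands $j$ and $j+1$. Such points are dense in $\{I_j=0\}$, and the meeting of two bands is a closed condition.

(3) On $M$ we have $\sum a_j=0$, and (10) gives $\lambda_j(z_0)=a_j+O(1)$. Therefore

$$H=\tfrac12\sum\lambda_j(z_0)^2+\text{const}=\tfrac12|a|^2+O(1+|a|).$$

Take $\xi$ large, in a closed subcone of the open chamber $\{\xi_1>\dots>\xi_n,\ \sum\xi_j=0\}$ with nonempty interior. Then $H-\xi\cdot a$ attains its minimum within $O(|\xi|^{1/2})$ of $\xi$, and so at an interior point of the action domain. Thus the image of $\nabla H$ contains an open set. By Sard's theorem the Hessian determinant is not identically zero. It is analytic on the connected interior, and the claim follows. ∎
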